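\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}

\title{Singularity of Discrete Random Matrices Modulo Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_n(\xi)$ be an $n\times n$ matrix whose entries are independent copies of a non-degenerate random variable $\xi$ in $\F_p$. We show that short linear relations account for the departure of its singularity probability from the universal limit, to every exponential order above $p^{-n}$. For every $\eps>0$ there are $K,c>0$ such that, for all primes $p\le e^{cn}$,
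\[
\PP[\det M_n(\xi)\ne0]=\prod_{i\ge1}(1-p^{-i})\cdot\PP[\text{no $K$ rows or $K$ columns are dependent}]+O((1/p+\eps)^n).
\]
The base $1/p$ is optimal. As a consequence, we obtain the analogue of the folklore singularity conjecture over every prime field. For instance, a random sign matrix is invertible modulo a fixed odd prime $p$ with probability
\[
\prod_{i\ge1}(1-p^{-i})\cdot\big(1-(2+o(1))n^22^{-n}\big).
\]
We determine the full distribution of the determinant to the same accuracy. For fixed $p$, we also show that its nonzero values are equidistributed with error $\exp(-cn^2)$.
\end{abstract}

\maketitle

\section{Introduction}

Write $M_n(\xi)$ for the $n\times n$ matrix with independent entries distributed as $\xi$. Why is such a matrix ever singular? Over the reals, the expected answer is that a few rows or a few columns happen to be dependent. To leading order this is now known for every finitely supported $\xi$, by work of Jain, Sah, and Sawhney \cite{JSS} and of Hu, Song, and Wu \cite{HSW}.

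Modulo a prime $p$ there is a second cause. Even a uniformly random matrix over $\F_p$ has corank $j$ with limiting probability
\[
\pi_j:=\frac{1}{|\GL_j(\F_p)|}\prod_{i>j}(1-p^{-i}),
\]
and this limit does not depend on the distribution of the entries. Our main result says that these are the only two causes, and that they act independently of each other.

Call $\xi\in\F_p$ \emph{$\alpha$-balanced} if $\PP[\xi=a]\le1-\alpha$ for all $a\in\F_p$. Let $\mc G_K$ be the event that any $K$ rows of $M_n(\xi)$ are linearly independent, and so are any $K$ columns.

\begin{theorem}\label{thm:main}
Fix $\alpha,\eps>0$. For every sufficiently large integer $K$ there exist $c,n_0>0$ such that the following holds. Let $n\ge n_0$, let $p\le e^{cn}$ be prime, and let $\xi\in\F_p$ be $\alpha$-balanced. Then for all $j\ge0$,
\begin{equation}\label{eq:main-rank}
\big|\PP[\dim\ker M_n(\xi)=j\wedge\mc G_K]-\pi_j\PP[\mc G_K]\big|\le(1/p+\eps)^n,
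\end{equation}
and for all $a\in\F_p^\times$,
\begin{equation}\label{eq:main-det}
\Big|\PP[\det M_n(\xi)=a]-\frac{\pi_0}{p-1}\PP[\mc G_K]\Big|\le(1/p+\eps)^n.
\end{equation}
\end{theorem}

An invertible matrix satisfies $\mc G_K$, so the case $j=0$ determines the singularity probability. Evaluating $\PP[\mc G_K]$ gives the following counterpart of the main formula of \cite{JSS}. Distributions which are uniform on a proper subset of $\F_p$ are allowed.

\begin{corollary}\label{cor:folklore}
Fix a prime $p$ and a random variable $\xi\in\F_p$ which is neither constant nor uniform on $\F_p$. Let $\kappa=\sum_a\PP[\xi=a]^2$, and let $h$ be the number of $t\in\F_p^\times$ for which $t\xi$ has the same distribution as $\xi$. There exists $c>0$ such that
\[
\PP[M_n(\xi)\text{ is singular}]=1-\pi_0+\pi_0\Big(2n\PP[\xi=0]^n+(1+O(e^{-cn}))\,h\,n(n-1)\kappa^n\Big).
\]
\end{corollary}

For integer matrices and large primes, the error falls below any prescribed exponential, and the correction factor stops depending on $p$. Let $\mc G_K^{\mathbb Q}$ denote the event $\mc G_K$ with independence taken over $\mathbb Q$.

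\begin{corollary}\label{cor:integer}
Fix $C>0$ and a non-constant, finitely supported, integer-valued $\xi$. There exist $K,p_1,c>0$ such that for all sufficiently large $n$ and all primes $p\in[p_1,e^{cn}]$,
\[
\big|\PP[p\nmid\det M_n(\xi)]-\pi_0\PP[\mc G_K^{\mathbb Q}]\big|\le e^{-Cn}.
\]
\end{corollary}

\begin{remark}
We make three comments on the scope of these results.
\begin{itemize}
\item The base $1/p$ in Theorem~\ref{thm:main} cannot be lowered. If $\xi$ is uniform on $\F_p$, then $M_n(\xi)$ is invertible with probability at least $\pi_0$, whereas $\PP[\mc G_K]\le1-p^{-n}$.
\item For sign matrices, $1-\PP[\mc G_K^{\mathbb Q}]$ is described by the series $4\binom n2(1/2)^n+16\binom n4(3/8)^n+\cdots$ which Arratia and DeSalvo \cite{AD} proposed for the singularity probability over $\mathbb Q$. Corollary~\ref{cor:integer} shows that this series gives the correct answer, to any fixed exponential order, modulo every prime in the stated range.
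\item We fall short of proving the same expansion in characteristic zero. That would follow if $p$ could be taken as large as $e^{Cn}$ for every $C$, but our argument needs $p\le e^{cn}$ with $c$ small.
\end{itemize}
\end{remark}

\subsection{Previous work}
Over the reals, Koml\'os \cite{Kom} proved that the singularity probability of a Bernoulli matrix tends to zero, and Kahn, Koml\'os, and Szemer\'edi \cite{KKS} proved an exponential bound. After improvements in \cite{TV,BVW}, Tikhomirov \cite{Tik} found the exponential rate. The leading asymptotic term is due to \cite{JSS} when $\xi$ is not uniform on its support, and to \cite{HSW} when it is.

Over a fixed finite field, universality of the limit $\pi_0$ was established by Charlap, Rees, and Robbins \cite{CRR} and by Kahn and Koml\'os \cite{KK}. Exponential error terms go back to Maples \cite{Map}; see also Nguyen and Wood \cite{NW} and Eberhard \cite{Ebe}. Wood \cite{Wood} proved universality of cokernels by computing moments, and Lvov \cite{Lvov} treated the joint distribution of the cokernel and the determinant. To our knowledge, the best error terms in this literature have the form $e^{-cn}$ with $c$ a small constant, which is too large to detect any term of the correction in Corollary~\ref{cor:folklore}.

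\subsection{Additional results}
Short relations change the probability that the determinant vanishes, but they do not favor one nonzero value over another. For fixed $p$, this holds with much greater accuracy than \eqref{eq:main-det} indicates.

\begin{theorem}\label{thm:quadratic}
Fix $\alpha>0$ and a prime $p$. There exists $c>0$ such that for all sufficiently large $n$, all $\alpha$-balanced $\xi\in\F_p$, and all $a,b\in\F_p^\times$,
\[
\big|\PP[\det M_n(\xi)=a]-\PP[\det M_n(\xi)=b]\big|\le\exp(-cn^2).
\]
\end{theorem}

For sign matrices both probabilities are multiples of $2^{-n^2}$, so an exponent of larger order than $n^2$ would force them to be equal.

\subsection{Overview of the techniques}
Most arguments in this area extract their final estimate from a single row. Our error can be far smaller than the probability of any one outcome of a row, so we work with the whole matrix at once. As in \cite{Wood}, we compute the expected number of $r$-tuples of kernel vectors. The difference is that we restrict to the event $\mc G_K$.

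\textbf{Unstructured vectors}: Write $\one[Mv=0]=p^{-n}\sum_u e(u^TMv)$, and sum over those $v$ at which the characteristic function of a row is exponentially small. Each nonzero coordinate of $u$ contributes an exponentially small factor to the expectation, so only $u$ of bounded support matter. Estimating these terms individually would lose too much. We instead complete the sum to all $v\in\F_p^n$, which turns the term indexed by $u$ into $\one[u^TM=0]$. For $u\ne0$ this vanishes identically in the absence of short relations. To retain enough independence, we replace the indicator of $\mc G_K$ by a truncated inclusion--exclusion.

\textbf{Structured vectors}: We must show that the remaining vectors rarely lie in the kernel, even after conditioning on many unstructured kernel vectors. Here we use the level set method of Hal\'asz \cite{Hal} and the row-swapping argument of Kahn, Koml\'os, and Szemer\'edi \cite{KKS}, in the form developed in \cite{TV,Map}.

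\textbf{Nonzero determinants}: Given all but $m$ rows, the conditional expectation of a multiplicative character of the determinant is, up to a phase, a function of their kernel. An exact orthogonality relation shows that this function has mean square $e^{-\Omega(mn)}$ on the Grassmannian. We then compare the distribution of the kernel with the uniform one. A related use of characters of the determinant appears in the communication lower bounds of Sun and Wang \cite{SW}.

\subsection{Notation}
Throughout, $\xi$ is $\alpha$-balanced and $M=M_n(\xi)$. We write $X$ for a vector of independent copies of $\xi$, whose length will be clear from context, and $X_S$ for its restriction to a set $S$ of coordinates. We let $|v|$ be the size of the support of $v$, and $e(x)=\exp(2\pi ix/p)$. The Gaussian binomial coefficient $\gb dr$ counts the $r$-dimensional subspaces of $\F_p^d$.

We may assume $\alpha,\eps\in(0,1/2)$. Fix integers $k\ge1024\eps^{-5}$ and $K\ge4\alpha^{-1}k^2\log k$, and set
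\[
\lambda=\frac1{4k^2},\qquad\beta=\frac{\lambda\alpha}4,\qquad\delta=\frac1{k(K+1)},\qquad\eta=(1/p+\eps)^n.
\]
Let $R$ be the least positive integer with $p^{-R^2/2}\le\eps^n$. We write $x\lesssim y$ if $x\le(np^R)^Cy$ for some $C$ depending only on $\alpha,\eps,K$. When $p\le e^{cn}$, we have
\begin{equation}\label{eq:pR}
p^R\le\exp\big((c+\sqrt{2c\log(1/\eps)})n\big).
\end{equation}
We always take $c$ sufficiently small and then $n$ sufficiently large in terms of $\alpha,\eps,K$. By \eqref{eq:pR}, the factor hidden in $\lesssim$ is then at most $e^{\theta n}$ for any prescribed constant $\theta>0$.

\subsection{Organization}
Section~\ref{sec:anti} contains the anticoncentration estimates. Sections~\ref{sec:structured} and~\ref{sec:short} treat structured vectors and short relations. The moment computation is in Section~\ref{sec:moments}, and the analysis of nonzero determinants is in Section~\ref{sec:det}. Section~\ref{sec:deduction} completes the proofs of Theorem~\ref{thm:main} and its corollaries.

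\section{Anticoncentration for subspaces}\label{sec:anti}

\subsection{Preliminaries}
We use the following observation of Odlyzko \cite{Odl} repeatedly.

\begin{lemma}\label{lem:odlyzko}
A vector with independent $\alpha$-balanced coordinates lies in a given subspace of codimension $s$ with probability at most $(1-\alpha)^s$.
\end{lemma}
\begin{proof}
On the subspace, some $s$ coordinates are functions of the remaining ones. Condition on the latter.
\end{proof}

Define
\[
\psi(t)=1-|\E e(t\xi)|^2,\qquad F(v)=\sum_i\psi(v_i),
\]
so that $|\E e(X\cdot v)|\le e^{-F(v)/2}$. If $\xi'$ is an independent copy of $\xi$, then $\psi(t)=\frac12\E|1-e(t(\xi-\xi'))|^2$. Since $|1-zz'|\le|1-z|+|1-z'|$ on the unit circle, Minkowski's inequality gives the first of the following two estimates. The second holds because $p^{-1}\sum_t\psi(t)=\PP[\xi\ne\xi']\ge\alpha$.
\begin{equation}\label{eq:F}
\sqrt{F(v+v')}\le\sqrt{F(v)}+\sqrt{F(v')},\qquad\frac1p\sum_{t\in\F_p}F(tv)\ge\alpha|v|.
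\end{equation}

Let $\xi^*$ equal $\xi-\xi'$ with probability $\lambda$ and $0$ otherwise. This variable is $\lambda\alpha$-balanced, and
\begin{equation}\label{eq:lazy}
e^{-2\lambda\psi(t)}\le\E e(t\xi^*)=1-\lambda\psi(t)\le e^{-\lambda\psi(t)}.
\end{equation}
Let $X^*$ be a vector of independent copies of $\xi^*$. For a subspace $W\le\F_p^N$, put
\[
\rho(W)=\PP[X\perp W],\qquad\rho^*(W)=\PP[X^*\perp W],\qquad\bar\rho(W)=\frac1{|W|}\sum_{v\in W}e^{-F(v)/2}.
\]
Fourier inversion and \eqref{eq:lazy} give
\begin{equation}\label{eq:rho}
\rho(W)\le\bar\rho(W)\le\frac1{|W|}\sum_{v\in W}e^{-F(v)/(2k^2)}\le\rho^*(W).
\end{equation}
In particular, $\rho^*(W)\ge1/|W|$.

\subsection{Comparison with lazy rows}
If $W$ has no vector of small support, then \eqref{eq:rho} can be improved by a large factor.

\begin{lemma}\label{lem:halasz}
Suppose that every nonzero $v\in W\le\F_p^N$ has $|v|>K$. Then
\[
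\bar\rho(W)\le\frac1{|W|}+\frac2k\rho^*(W).
\]
\end{lemma}
\begin{proof}
Let $L(x)=\{v\in W:F(v)\le x\}$ and $x_0=\alpha K/k^2$, so $x_0\ge4\log k$. Suppose $x\le x_0$. By \eqref{eq:F}, the $k$-fold sumset $kL(x)$ is contained in $L(k^2x)$, and the latter contains no nonzero subspace. Since $0\in kL(x)$, the stabilizer of $kL(x)$ is trivial. Kneser's theorem \cite{Kne} states that a sumset $A_1+\dots+A_k$ of nonempty finite sets with trivial stabilizer has size at least $\sum_i|A_i|-(k-1)$. Hence $|L(x)|-1\le|L(k^2x)|/k$ for $x\le x_0$. It follows that
\begin{align*}
|W|\bar\rho(W)-1&=\int_0^\infty\tfrac12e^{-x/2}(|L(x)|-1)\,dx\\
&\le\frac1k\int_0^\infty\tfrac12e^{-x/2}|L(k^2x)|\,dx+\int_{x_0}^\infty\tfrac12e^{-x/2}|L(x)|\,dx\\
&=\frac1k\sum_{v\in W}e^{-F(v)/(2k^2)}+\sum_{v\in W}e^{-\max(F(v),x_0)/2}.
\end{align*}
Each term of the last sum is at most $e^{-x_0/4}e^{-F(v)/4}\le k^{-1}e^{-F(v)/(2k^2)}$. Now apply \eqref{eq:rho}.
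\end{proof}

The next lemma is the swapping argument of \cite{KKS,TV}.

\begin{lemma}\label{lem:swap}
Let $B$ be an $N\times n$ matrix of independent copies of $\xi$, where $n/2\le N\le n$. Let $S\subseteq[n]$ have size at most $n/6$, and let $Y$ be obtained from $X^*$ by setting the coordinates in $S$ to zero. Form $B^*$ from $B$ by replacing the first $\ell=\lfloor n/3\rfloor$ rows with independent copies of $Y$. If a subspace $W\le\F_p^n$ satisfies
\[
\PP[Y\perp W]\ge e^{-\beta n}\qquad\text{and}\qquad\rho(W)\le\frac4{\eps k}\PP[Y\perp W],
\]
then $\PP[\ker B=W]\le\eps^n\PP[\ker B^*=W]$.
\end{lemma}
\begin{proof}
Put $\sigma=\PP[Y\perp W]$, and take independent copies $Y_1,\dots,Y_\ell$ of $Y$, independent of $B$. Condition on all of them being orthogonal to $W$. By Lemma~\ref{lem:odlyzko}, each then lies in the span of its predecessors with probability at most $(1-\lambda\alpha)^{n/2}/\sigma\le e^{-\beta n}$. So they are linearly independent with conditional probability at least $1/2$.

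Suppose that this happens and that $\ker B=W$. The rows of $B$ span $W^\perp$, so some $N-\ell$ of them span $W^\perp$ together with $Y_1,\dots,Y_\ell$. The other $\ell$ rows are orthogonal to $W$. A union bound over the choice of rows gives
\[
\tfrac12\sigma^\ell\,\PP[\ker B=W]\le\binom N\ell\rho(W)^\ell\,\PP[\ker B^*=W].
\]
Finally, $2^{n+1}(4/(\eps k))^{n/4}\le\eps^n$ by the choice of $k$.
\end{proof}

\section{Structured vectors}\label{sec:structured}

\subsection{Preliminaries}

\begin{definition}
A vector $v\in\F_p^n$ is \emph{structured} if $F(v)\le\delta n$. A subspace is \emph{unstructured} if its only structured vector is $0$. A tuple of vectors is \emph{unstructured} if it is linearly independent and has unstructured span.
\end{definition}

\begin{lemma}\label{lem:count}
The proportion of vectors in $\F_p^n$ which are structured is at most $(1/p+4/k)^n$.
\end{lemma}
\begin{proof}
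Apply Lemma~\ref{lem:halasz} to the span of $(1,\dots,1)\in\F_p^{K+1}$ to get $p^{-1}\sum_te^{-(K+1)\psi(t)/2}\le1/p+2/k$. By Markov's inequality for $e^{-(K+1)F(v)/2}$, the proportion is at most $(e^{1/(2k)}(1/p+2/k))^n\le(1/p+4/k)^n$.
\end{proof}

For a subspace $V$, write $\PP_V$ and $\E_V$ for probability and expectation conditioned on $MV=0$. The rows of $M$ remain independent under $\PP_V$. Put $\tau=e^{-\lambda\delta n/2}$.

\begin{lemma}\label{lem:condition}
Let $(v_1,\dots,v_r)$ be unstructured with span $V$, where $0\le r\le2R$. Let $S\subseteq[n]$ have size at most $\delta n/2$. For all $b\in\F_p^r$,
\begin{equation}\label{eq:equi}
\PP[X\cdot v_i=b_i\text{ for all }i\mid X_S]=(1\pm\tau)p^{-r},\qquad\rho^*(V)=(1\pm\tau)p^{-r}.
\end{equation}
Consequently:
\begin{enumerate}
\item $\frac12p^{-rn}\le\PP[MV=0]\le2p^{-rn}$;
\item if $\mc E$ is determined by $s$ given rows, then $\PP_V[\mc E]\le(2p^r)^s\PP[\mc E]$;
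\item if $\mc E$ is determined by the columns in $S$, then $\PP_V[\mc E]\le2\PP[\mc E]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every nonzero $v\in V$ has $F(v)>\delta n$, and the coordinates in $S$ contribute at most $\delta n/2$ to this. By Fourier inversion, the relative errors in \eqref{eq:equi} are at most $p^re^{-\delta n/4}$ and $p^re^{-\lambda\delta n}$. Both are at most $\tau$ by \eqref{eq:pR}. Taking $S=\emptyset$ gives (1) and (2). For (3), note that conditioning on $X\perp V$ multiplies the probability of each value of $X_S$ by at most $(1+\tau)/(1-\tau)$.
\end{proof}

\subsection{The structure theorem}
Let $\mc H$ be the event that $\mc G_K$ holds and $\ker M$ is unstructured.

\begin{proposition}\label{prop:structure}
If $V$ is unstructured and $\dim V\le2R$, then $\PP_V[\mc G_K\setminus\mc H]\lesssim\eta$.
\end{proposition}
\begin{proof}
Let $r=\dim V$. On the event in question, $W=\ker M$ contains $V$ and a structured vector outside $V$, and every nonzero vector of $W$ has support larger than $K$. Write $d=\dim W$. We divide the possible $W$ into three classes.

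\textbf{Case I: $\rho^*(W)<e^{-\beta n}$.} Since $\rho^*(W)\ge p^{-d}$, we have $d>\beta/c$. Some $n-d$ rows of $M$ already have kernel $W$. Given those rows, each other row is orthogonal to $W$ with $\PP_V$-probability
\[
\rho(W)/\rho(V)\le2p^re^{-\beta n}\le e^{-\beta n/2}.
\]
Summing over sets of rows, this case contributes at most $2^n\exp(-\beta^2n/(2c))\le\eps^n$.

\textbf{Case II: $\rho(W)\le(1+\eps)p^{-d}$.} The space $W$ is spanned by $V$, one structured vector, and $d-r-1$ further vectors. By Lemma~\ref{lem:count}, there are at most $(1/p+4/k)^np^{(d-r)n}$ choices for each $d$. Each lies in the kernel with $\PP_V$-probability at most $2(1+\eps)^np^{-(d-r)n}$. This case therefore contributes at most $2n(1+\eps)^n(1/p+4/k)^n\le2n\eta$.

\textbf{Case III: neither of the above holds.} By \eqref{eq:rho} and Lemma~\ref{lem:halasz},
\[
\frac\eps2\rho(W)\le\rho(W)-p^{-d}\le\frac2k\rho^*(W).
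\]
So Lemma~\ref{lem:swap} applies with $B=M$ and $S=\emptyset$. Summing over these $W$, all of which contain $V$, gives a contribution of at most $\eps^n\PP[M^*V=0]/\PP[MV=0]$. This is at most $4\eps^n$ by \eqref{eq:equi}.
\end{proof}

\section{Short relations}\label{sec:short}

A \emph{short circuit} is a minimal dependent set of at most $K$ rows, or of at most $K$ columns, of $M$. Let $Z$ be the number of short circuits. Then $Z\le2n^K$ and $\mc G_K=\{Z=0\}$. Fix an integer $q$ with $(1-\alpha)^{q/2}\le\eps$, let $J=2^{qK+1}$, and define
\[
w=\sum_{i=0}^J(-1)^i\binom Zi.
\]
The binomial theorem shows that $w=\one_{\mc G_K}$ whenever $Z\le J$. Also, $w$ is a signed sum of $n^{O(1)}$ indicators, each determined by at most $JK$ rows and at most $JK$ columns. In particular, $|w|\lesssim1$.

\begin{lemma}\label{lem:weight}
If $V$ is unstructured and $\dim V\le2R$, then $\PP_V[Z>J]\lesssim\eps^n$ and $\E_V|w-\one_{\mc H}|\lesssim\eta$.
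\end{lemma}
\begin{proof}
If $Z>J$, there are more than $2^{qK}$ short circuits of one kind, say among the rows. A union of fewer than $q$ of them has at most $2^{qK}$ subsets. We may therefore choose $q$ circuits greedily, none contained in the union of the earlier ones. The corresponding relations are linearly independent. So there is a set of at most $qK$ rows, some $q$ of which lie in the span of the others.

For a given choice of indices, Lemma~\ref{lem:odlyzko} bounds the unconditioned probability of this by $(1-\alpha)^{q(n-qK)}\le\eps^n$. The same holds for columns. A union bound and parts (2) and (3) of Lemma~\ref{lem:condition} give the first claim. The second follows from the first and Proposition~\ref{prop:structure}.
\end{proof}

We also need to exclude somewhat longer relations among the rows. Let
\[
K'=JK+\big\lceil4\log(1/\eps)/(\lambda\delta)\big\rceil,\qquad D=\#\{u\in\F_p^n:0<|u|\le K',\ u^TM=0\}.
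\]

\begin{lemma}\label{lem:left}
If $V$ is unstructured and $\dim V\le2R$, then $\E_V[|w|D]\lesssim\eta$.
\end{lemma}
\begin{proof}
The number of $u$ with $|u|\le K'$ is $\lesssim1$, so $|w|D\lesssim1$. If $wD\ne0$, then either $Z>J$, or $u^TM=0$ for some $u$ with $K<|u|\le K'$. The first event is handled by Lemma~\ref{lem:weight}. For a fixed $u$ as in the second, Lemma~\ref{lem:halasz} applied to its span gives $\PP[u^TM=0]\le(1/p+2/k)^n\le\eta$. This event is determined by at most $K'$ rows, so Lemma~\ref{lem:condition}(2) and a union bound finish the proof.
\end{proof}

\section{Unstructured vectors}\label{sec:moments}

Let $N_r$ be the number of unstructured $r$-tuples in $\ker M$, with $N_0=1$. The following is our key estimate.

\begin{proposition}\label{prop:moments}
For $0\le r\le2R$, we have $\big|\E[\one_{\mc H}N_r]-\PP[\mc H]\big|\lesssim\eta$.
\end{proposition}
\begin{proof}
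Let $1\le r\le2R$, and fix an unstructured $(r-1)$-tuple with span $V$. Let $\Omega$ be the set of vectors which extend it to an unstructured $r$-tuple, and let $Q=\#\{v\in\Omega:Mv=0\}$. Then
\[
Q=\sum_{u\in\F_p^n}Q_u,\qquad Q_u=p^{-n}\sum_{v\in\Omega}e(u^TMv).
\]

\textbf{Step 1: }We first treat $|u|\le K'$. If $v\notin\Omega$, then $tv+y$ is structured for some $t\in\F_p^\times$ and $y\in V$. Lemma~\ref{lem:count} therefore gives $p^{-n}|\F_p^n\setminus\Omega|\le p^r\eta$. Completing the sum over $v$, we find that for every matrix $M$ and every $u$,
\[
\big|Q_u-\one[u^TM=0]\big|\le p^r\eta.
\]
It follows that $\big|\sum_{|u|\le K'}Q_u-1-D\big|\lesssim\eta$. Multiplying by $w$ and using Lemma~\ref{lem:left}, we obtain
\begin{equation}\label{eq:small-u}
\Big|\sum_{|u|\le K'}\E_V[wQ_u]-\E_V[w]\Big|\lesssim\eta.
\end{equation}

\textbf{Step 2: }Next we treat $|u|>K'$. Fix $v\in\Omega$ and one of the indicators $\one_{\mc E}$ which make up $w$. The event $\mc E$ is determined by a set $I$ of rows and a set $S$ of columns, with $|I|,|S|\le JK$. Under $\PP_V$, condition on all entries in these rows and columns. The rows outside $I$ are still independent.

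Apply \eqref{eq:equi} to our $(r-1)$-tuple and to its extension by $v$. This shows that for $i\notin I$, the coordinate $(Mv)_i$ takes each value with conditional probability $(1\pm3\tau)/p$. Hence
\[
\big|\E_V[\one_{\mc E}\,e(u^TMv)]\big|\le(3\tau)^{|\supp(u)\setminus I|}.
\]
We have $3np\tau\le e^{-\lambda\delta n/4}$, so the choice of $K'$ gives
\[
\sum_{|u|>K'}\big|\E_V[\one_{\mc E}\,e(u^TMv)]\big|\le p^{JK}\sum_{s>K'-JK}(3np\tau)^s\lesssim\eps^n.
\]
Sum over the indicators in $w$, and over $v\in\Omega$ with weight $p^{-n}$. Together with \eqref{eq:small-u}, this yields
\begin{equation}\label{eq:one-step}
\big|\E_V[wQ]-\E_V[w]\big|\lesssim\eta.
\end{equation}

\textbf{Step 3: }Multiply \eqref{eq:one-step} by $\PP[MV=0]\le2p^{-(r-1)n}$, and sum over the at most $p^{(r-1)n}$ unstructured $(r-1)$-tuples. The result is $|\E[wN_r]-\E[wN_{r-1}]|\lesssim\eta$. Since $2R\le n$, telescoping gives $|\E[wN_r]-\E[w]|\lesssim\eta$.

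In the same way, summing the second bound of Lemma~\ref{lem:weight} over unstructured $r$-tuples gives $\E[|w-\one_{\mc H}|N_r]\lesssim\eta$ for $0\le r\le2R$. We may therefore replace $w$ by $\one_{\mc H}$ in both terms.
\end{proof}

\section{Nonzero determinants}\label{sec:det}

Let $\chi$ be a nontrivial character of $\F_p^\times$, extended by $\chi(0)=0$. For $a\in\F_p^\times$, orthogonality gives
\begin{equation}\label{eq:characters}
\PP[\det M=a]-\frac{\PP[\det M\ne0]}{p-1}=\frac1{p-1}\sum_{\chi\text{ nontrivial}}\overline{\chi(a)}\,\E\chi(\det M).
\end{equation}
Our goal in this section is to bound $\E\chi(\det M)$.

\subsection{An orthogonality estimate}
Let $1\le m\le n/4$. Write $B$ for the first $n-m$ rows of $M$ and $A$ for the last $m$. For an $m$-dimensional subspace $W\le\F_p^n$, choose an $n\times m$ matrix $T$ whose columns span $W$, and put
\[
g(W)=|\E\chi(\det(AT))|.
\]
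This does not depend on the choice of $T$. If $\dim\ker B>m$, then $\det M=0$. If $\ker B=W$, complete $T$ to an invertible matrix $(T'\ T)$. The product $M(T'\ T)$ is block triangular, so $\det M$ equals $\det(AT)$ times a nonzero factor which does not depend on $A$. Also, $\PP[\ker B=W]\le\rho(W)^{n-m}$. By Cauchy--Schwarz, any family $\mc W$ of $m$-dimensional subspaces therefore satisfies
\begin{equation}\label{eq:CS}
|\E\chi(\det M)|\le\PP[\dim\ker B=m\wedge\ker B\notin\mc W]+\Big(\sum_{W\in\mc W}\rho(W)^{n-m}g(W)^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:orthogonal}
Let $W_0\le\F_p^n$ have dimension $d<m$. Summing over $m$-dimensional $W$, we have
\[
\sum_{W\supseteq W_0}g(W)^2\le2^{m+2}p^{(n-m)(m-d)}e^{-\alpha(m-d)n/2}.
\]
\end{lemma}
\begin{proof}
Let $T=(T_0\ T_1)$, where the columns of $T_0$ are a fixed basis of $W_0$ and $T_1$ is a uniformly random $n\times(m-d)$ matrix. Each $W\supseteq W_0$ is the column span of $T$ for $\prod_{i=d}^{m-1}(p^m-p^i)\ge p^{m(m-d)}/4$ choices of $T_1$. Thus, with $A'$ an independent copy of $A$,
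\[
\sum_{W\supseteq W_0}g(W)^2\le4p^{(n-m)(m-d)}\,\E_{A,A'}\E_T\big[\chi(\det(AT))\overline{\chi(\det(A'T))}\big].
\]

Suppose that some vector $x^T=z^TA$ in the row space of $A$ is orthogonal to $W_0$ and lies outside the row space of $A'$. Choose $y$ with $A'y=0$ and $x^Ty=1$, and choose $t\in\F_p^\times$ with $\chi(t)\ne1$. The matrix $U=I+(t-1)yx^T$ has determinant $t$ and satisfies
\[
UT_0=T_0,\qquad A'U=A',\qquad AU=(I+(t-1)Ayz^T)A.
\]
The $m\times m$ factor on the right has determinant $1+(t-1)z^TAy=t$. So replacing $T$ by $UT$ preserves its distribution and multiplies the inner expectation by $\chi(t)$. That expectation is therefore zero.

If there is no such $x$, then appending the rows of $A$ to $A'$ raises the rank by at most $d$. So when these rows are appended one at a time, at least $m-d$ of them lie in the span of the earlier rows. By Lemma~\ref{lem:odlyzko}, this has probability at most $2^m(1-\alpha)^{(m-d)(n-2m)}\le2^me^{-\alpha(m-d)n/2}$.
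\end{proof}

\subsection{Fixed primes}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
By \eqref{eq:F}, some $t_0$ has $\psi(t_0)\ge\alpha$. Since $t_0$ is a sum of fewer than $p$ copies of any $t\ne0$, we get $\psi(t)\ge\alpha/p^2$ for all $t\ne0$.

Choose $\gamma=\gamma(\alpha,p)>0$ so that at most $e^{\alpha n/4}$ vectors have $|v|\le\gamma n$, and call these vectors sparse. Choose $\theta\in(0,1/4)$ with $\theta\log p\le\alpha\gamma/(2p^2)$, and let $m=\lfloor\theta n\rfloor$. Let $\mc W$ consist of the $m$-dimensional $W$ with $\rho(W)\le e^{\alpha m/4}p^{-m}$. By Lemma~\ref{lem:orthogonal} with $W_0=0$, the sum in \eqref{eq:CS} is at most $2^{m+2}e^{-\alpha mn/4}$.

Now let $W\notin\mc W$ have dimension $m$. By \eqref{eq:rho},
\[
e^{\alpha m/4}<\sum_{v\in W}e^{-F(v)/2}\le\#\{v\in W:v\text{ is sparse}\}+p^me^{-\alpha\gamma n/(2p^2)},
\]
and the last term is at most $1$. So $W$ contains $s=\lfloor\alpha m/(8\log p)\rfloor$ linearly independent sparse vectors. By Lemma~\ref{lem:odlyzko} and a union bound, $\ker B$ contains such a tuple with probability at most
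\[
e^{\alpha sn/4}(1-\alpha)^{s(n-m)}\le e^{-\alpha sn/2}.
\]
Both $m$ and $s$ are linear in $n$. Hence \eqref{eq:CS} gives $|\E\chi(\det M)|\le e^{-\Omega(n^2)}$, and the theorem follows from \eqref{eq:characters}.
\end{proof}

\subsection{Large primes}

\begin{proposition}\label{prop:det}
For all $p\le e^{cn}$, we have $|\E\chi(\det M)|\lesssim\eps^n$.
\end{proposition}
\begin{proof}
Let $m$ be an even constant with $e^{-\alpha m/4}\le\eps^2/2$. To each $m$-dimensional $W$ we associate a set $S$ as follows. Start with $S=\emptyset$. As long as some $v\in W$ has $1\le|\supp(v)\setminus S|\le K$, add the support of one such $v$ to $S$. Each step increases $\dim(W\cap\F_p^S)$, so the process ends with $|S|\le Km$.

Let $W_0=W\cap\F_p^S$ and $d=\dim W_0$. Let $W'$ be the projection of $W$ to the coordinates outside $S$. It has dimension $m-d$, and its nonzero vectors have support larger than $K$. The number of possible pairs $(S,W_0)$ is $\lesssim1$.

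Let $\mc W$ consist of those $W$ with $d<m/2$ and $\rho(W)\le2p^{d-m}$. Applying Lemma~\ref{lem:orthogonal} for each $W_0$, we get
\[
\sum_{W\in\mc W}\rho(W)^{n-m}g(W)^2\lesssim2^ne^{-\alpha mn/4}\le\eps^{2n}.
\]
It remains to bound the first term of \eqref{eq:CS}.

\textbf{Case I: $d\ge m/2$.} There is a set of at most $Km$ columns of $B$, some $m/2$ of which lie in the span of the others. By Lemma~\ref{lem:odlyzko}, this has probability $\lesssim(1-\alpha)^{(m/2)(n-m-Km)}\le\eps^n$.

\textbf{Case II: $\rho(W)>2p^{d-m}$.} A complement $W_1$ of $W_0$ in $W$ projects bijectively onto $W'$, and projection does not increase $F$. So \eqref{eq:rho} and Lemma~\ref{lem:halasz} give
\[
\rho(W)\le\rho(W_1)\le\bar\rho(W')\le p^{d-m}+\frac2k\rho^*(W').
\]
Thus $\rho(W)\le(4/k)\rho^*(W')$. With $Y$ as in Lemma~\ref{lem:swap}, we have $\PP[Y\perp W]=\rho^*(W')\ge p^{-m}\ge e^{-\beta n}$. By that lemma, the subspaces in this case with a given $S$ have total probability at most $\eps^n$. Summing over $S$ completes the proof.
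\end{proof}

\section{Deduction of Theorem~\ref{thm:main} and its corollaries}\label{sec:deduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=\dim\ker M$, and abbreviate $G_r=|\GL_r(\F_p)|$, so that $G_r\ge p^{r^2}/4$. On $\mc H$ we have $N_r=G_r\gb dr$. Proposition~\ref{prop:moments} therefore gives
\begin{equation}\label{eq:binomial-moments}
\Big|G_r\,\E\Big[\one_{\mc H}\gb dr\Big]-\PP[\mc H]\Big|\lesssim\eta\qquad(0\le r\le2R).
\end{equation}

For $f\ge1$, the recursion $\gb fs=p^s\gb{f-1}s+\gb{f-1}{s-1}$ shows by telescoping that
\[
\sum_{s<R}(-1)^sp^{\binom s2}\gb fs=(-1)^{R-1}p^{\binom R2}\gb{f-1}{R-1}.
\]
This has absolute value at most $p^{\binom R2}\gb fR$. For $f=0$ the sum equals $1$. Take $f=d-j$, multiply by $\gb dj$, and use $\gb dj\gb{d-j}s=\gb{j+s}j\gb d{j+s}$ and $\gb{j+s}j=G_{j+s}/(p^{js}G_jG_s)$. We obtain
\begin{equation}\label{eq:bonferroni}
\Big|\one[d=j]-\sum_{s<R}(-1)^sa_sG_{j+s}\gb d{j+s}\Big|\le a_RG_{j+R}\gb d{j+R},\qquad a_s:=\frac{p^{\binom s2-js}}{G_jG_s}.
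\end{equation}
This holds trivially when $d<j$ as well. Note that $a_s\le16p^{-s^2/2}$, and that Euler's identity gives
\[
\sum_{s\ge0}(-1)^sa_s=\frac1{G_j}\sum_{s\ge0}\frac{(-p^{-j})^s}{\prod_{i=1}^s(p^i-1)}=\frac1{G_j}\prod_{i>j}(1-p^{-i})=\pi_j.
\]

Suppose $j\le R$. Multiply \eqref{eq:bonferroni} by $\one_{\mc H}$, take expectations, and apply \eqref{eq:binomial-moments}. Since $p^{-R^2/2}\le\eps^n$, we get
\[
\big|\PP[d=j\wedge\mc H]-\pi_j\PP[\mc H]\big|\lesssim\eta.
\]
The same bound holds for $j>R$, because then $\pi_j\le4p^{-R^2}$ and $\PP[d=j\wedge\mc H]\le\E[\one_{\mc H}\gb dR]\lesssim p^{-R^2}$. By Proposition~\ref{prop:structure} with $V=0$, we may replace $\mc H$ by $\mc G_K$. So the left side of \eqref{eq:main-rank} is $\lesssim\eta$. Combining the case $j=0$ with \eqref{eq:characters} and Proposition~\ref{prop:det}, the left side of \eqref{eq:main-det} is also $\lesssim\eta$.

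For $c$ small and $n$ large, \eqref{eq:pR} shows that both quantities are at most $(1+\eps)^n\eta\le(1/p+2\eps)^n$. Replacing $\eps$ by $\eps/2$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:folklore}]
Write $p_a=\PP[\xi=a]$ and $\phi(t)=\E e(t\xi)$. Since $\xi$ is not uniform on $\F_p$, we have $\kappa>1/p$. Apply Theorem~\ref{thm:main} with $1/p+\eps<\kappa$ and $K\ge2$. It then suffices to show that
\[
1-\PP[\mc G_K]=2np_0^n+h\,n(n-1)\kappa^n+O(\kappa_1^n)\quad\text{for some }\kappa_1<\kappa.
\]

The complement of $\mc G_K$ is the union of the $O(n^K)$ events $Mv=0$ and $v^TM=0$, where $0<|v|\le K$ and $v$ is taken up to scaling. Each has probability $\PP[X\cdot v=0]^n$. For $|v|=1$ the base is $p_0$. For $v=e_i-te_j$ the base is $\sum_ap_{ta}p_a$, which by Cauchy--Schwarz is at most $\kappa$, with equality exactly when $t\xi$ is distributed as $\xi$. For $|v|\ge3$, H\"older's inequality bounds the base by
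\[
\frac1p\sum_t|\phi(t)|^3<\frac1p\sum_t|\phi(t)|^2=\kappa.
\]
The inequality is strict because $0<|\phi(t)|<1$ for some $t$. The union bound now gives the required upper bound.

For the lower bound, it suffices to control pairwise intersections of the events with $|v|\le2$. Two distinct column events hold in a given row with probability at most $\max(p_0^2,p_0\kappa,\kappa^2,\sum_ap_a^3)$, which is less than $\kappa$. The same applies to two row events. A row event and a column event become independent after discarding at most two equations from each, so they hold together with probability at most $\max(p_0,\kappa)^{2(n-2)}$. As $\max(p_0,\kappa)^2<\kappa$, Bonferroni's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integer}]
Suppose $|\xi|\le H$ almost surely. Take $K$ from Theorem~\ref{thm:main} with $\alpha=1-\max_a\PP[\xi=a]$ and $\eps=e^{-C}/2$. Choose $p_1>\max(1/\eps,2H,K!H^K)$. For $p\ge p_1$, the reduction of $\xi$ modulo $p$ is $\alpha$-balanced, and a $K\times K$ minor vanishes modulo $p$ only if it vanishes over $\mathbb Q$. Hence $\mc G_K=\mc G_K^{\mathbb Q}$, and the result is \eqref{eq:main-rank} with $j=0$.
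\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} R. Arratia and S. DeSalvo, \emph{On the singularity of random Bernoulli matrices---novel integer partitions and lower bound expansions}, Ann. Comb. 17 (2013).

\bibitem{BVW} J. Bourgain, V. Vu, and P. M. Wood, \emph{On the singularity probability of discrete random matrices}, J. Funct. Anal. 258 (2010).

\bibitem{CRR} L. S. Charlap, H. D. Rees, and D. P. Robbins, \emph{The asymptotic probability that a random biased matrix is invertible}, Discrete Math. 82 (1990).

\bibitem{Ebe} S. Eberhard, \emph{The characteristic polynomial of a random matrix}, Combinatorica 42 (2022).

\bibitem{Hal} G. Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977).

\bibitem{HSW} X. Hu, Z. Song, and X. Wu, \emph{Sharp singularity asymptotics for discrete random matrices}, arXiv:2609.39463.

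\bibitem{JSS} V. Jain, A. Sah, and M. Sawhney, \emph{Singularity of discrete random matrices}, Geom. Funct. Anal. 31 (2021).

\bibitem{KK} J. Kahn and J. Koml\'os, \emph{Singularity probabilities for random matrices over finite fields}, Combin. Probab. Comput. 10 (2001).

\bibitem{KKS} J. Kahn, J. Koml\'os, and E. Szemer\'edi, \emph{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. 8 (1995).

\bibitem{Kne} M. Kneser, \emph{Absch\"atzung der asymptotischen Dichte von Summenmengen}, Math. Z. 58 (1953).

\bibitem{Kom} J. Koml\'os, \emph{On the determinant of $(0,1)$ matrices}, Studia Sci. Math. Hungar. 2 (1967).

\bibitem{Lvov} N. Lvov, \emph{Universality results for random matrices over finite local rings}, arXiv:2601.10821.

\bibitem{Map} K. Maples, \emph{Singularity of random matrices over finite fields}, arXiv:1012.2372.

\bibitem{NW} H. H. Nguyen and M. M. Wood, \emph{Random integral matrices: universality of surjectivity and the cokernel}, Invent. Math. 228 (2022).

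\bibitem{Odl} A. M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A 47 (1988).

\bibitem{SW} X. Sun and C. Wang, \emph{Randomized communication complexity for linear algebra problems over finite fields}, STACS 2012.

\bibitem{TV} T. Tao and V. Vu, \emph{On the singularity probability of random Bernoulli matrices}, J. Amer. Math. Soc. 20 (2007).

\bibitem{Tik} K. Tikhomirov, \emph{Singularity of random Bernoulli matrices}, Ann. of Math. 191 (2020).

\bibitem{Wood} M. M. Wood, \emph{Random integral matrices and the Cohen--Lenstra heuristics}, Amer. J. Math. 141 (2019).

\end{thebibliography}

\end{document}
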